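# Landau damping with screened interactions: no derivatives in dimension $d\ge3$, and the case $d=1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove nonlinear Landau damping near Penrose-stable equilibria of the screened Vlasov equation on $\mathbb R^d\times\mathbb R^d$, $d\ge 3$, for perturbations that are small in a localized $L^p$ norm with $p>d$. The data may be discontinuous and unbounded. For $d=3$ the result fails for every $p<3$. Smooth data that are small only in this norm obey the decay rates of Bedrossian, Masmoudi and Mouhot, however large their derivatives are. We also prove Landau damping in the remaining open dimension $d=1$, for Gevrey-2 data.

## 1. Introduction

We study
$$\partial_th+v\cdot\nabla_xh+E\cdot\nabla_v(\mu+h)=0,\qquad E=-\nabla W*\rho,\qquad \rho=\int h\,dv,\qquad h(0)=h_0. \tag{1}$$
Write $\langle x\rangle=1+|x|$ and $\hat f(k)=\int e^{-ik\cdot x}f\,dx$. Throughout, $\mu(v)$ is a real Schwartz function, and $W$ is real and even with $|\partial^\beta\hat W(k)|\lesssim_\beta\langle k\rangle^{-2-|\beta|}$. We assume the Penrose condition
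$$\inf_{k\ne0,\ \operatorname{Re}z\ge0}\Big|1+\hat W(k)\int_0^\infty e^{-zt}|k|^2t\,\hat\mu(kt)\,dt\Big|>0. \tag{2}$$
The main example is $\hat W=(1+|k|^2)^{-1}$ with $\mu$ Maxwellian. By a solution we mean a weak solution for which $\mu+h$ is transported by the characteristic flow of $E$.

### Previous results

**Dimension $d\ge3$.** Bedrossian, Masmoudi and Mouhot [BMM] treated data small in a weighted $H^\sigma$ space, with $\sigma>36$ for $d=3$. In that dimension they obtained $|\hat\rho(t,k)|\lesssim\langle k,kt\rangle^{-\sigma+c}$, $\|E\|_\infty\lesssim\langle t\rangle^{-4}$, and Sobolev scattering at rate $t^{-3/2}$.

Han-Kwan, Nguyen and Rousset [HNR] reduced the smallness assumption to Lipschitz norms and remarked that Hölder norms would suffice. Higher derivatives are treated in [N]. Huang, Nguyen and Xu [HNX1] obtained sharp rates in Hölder–Besov spaces. The two-species theorem of [WXX] allows large species, but their difference must be small together with its gradient.

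All these results need smallness of a positive number of derivatives. Results without that assumption were known near vacuum, $\mu=0$ [P, HH].

**Dimensions $1$ and $2$.** The case $d=2$ is settled in [HNX2], whose authors note that their method fails for $d=1$. For $d=1$ and $\mu=0$, [IRW] proved long-time stability, and Wei [W] proved global decay for Gevrey-2 data. To my knowledge the case $d=1$, $\mu\neq0$ has remained open; see also the discussion in [HL].

### New results

Let
$$\|h\|_{\mathcal A^p}=\sum_Q\|h\|_{L^p(Q)},$$
where $Q$ runs over the unit lattice cubes of $\mathbb R^{2d}$. This norm is locally $L^p$ and globally $L^1$. It involves neither derivatives nor moments.

**Theorem 1 (no derivatives).** Let $3\le d<p<\infty$ and $\alpha=d-d/p$. There is $\varepsilon_0=\varepsilon_0(d,p,W,\mu)>0$ such that, if $\varepsilon=\|h_0\|_{\mathcal A^p}\le\varepsilon_0$, then (1) has a global solution with
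$$\|E(t)\|_{L^\infty\cap W^{1,p}}\lesssim\varepsilon\langle t\rangle^{-\alpha},\qquad \|\rho(t)\|_1+\langle t\rangle^\alpha\|\rho(t)\|_p\lesssim\varepsilon\log(2+t),\qquad\|h(t)\|_p\lesssim\varepsilon .$$
As $t\to\infty$, $t^\alpha\|E(t)\|_{L^\infty\cap W^{1,p}}\to0$, and $h(t,x+tv,v)$ converges strongly in $L^p$ to some $h_\infty$.

If also $h_0\in\mathcal A^\infty$, of any size, this is the unique solution for which $\int|\mu+h|\,dv$ is bounded on bounded time intervals.

The uniform rate $t^{-\alpha}$ is optimal already for free transport. Indeed, $h_0=T^{d/p}a(x)a(Tv)$ gives $\rho(T)=T^{-\alpha}a*a$.

**Theorem 2 (large derivatives).** In Theorem 1, suppose also that $\partial^\beta_{x,v}h_0\in\mathcal A^p$ for $|\beta|\le n$, where $n\ge d+3$, with norms of any size. Then
$$|\hat\rho(t,k)|\lesssim\langle k,kt\rangle^{-n},\qquad\|\nabla^jE(t)\|_\infty\lesssim\langle t\rangle^{-d-1-j}\quad(0\le j\le n-d-2).$$
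If moreover $\langle v\rangle^M\partial^\beta h_0\in L^2$ for $|\beta|\le n-d-2$, then
$$\big\|\langle v\rangle^M\partial^\beta\big(h(t,x+tv,v)-h_\infty\big)\big\|_2\lesssim\langle t\rangle^{-d/2}\qquad(|\beta|\le n-d-3).$$
The constants depend on these norms of $h_0$, but $\varepsilon_0$ does not.

By Cauchy–Schwarz and Sobolev embedding, the data of [BMM] satisfy these hypotheses with $n=\lfloor\sigma\rfloor-3$. So all three decay statements of [BMM] hold with smallness in $\mathcal A^p$ alone.

**Theorem 3 (the exponent $3$ is sharp).** Let $d=3$, $\hat W=-(1+|k|^2)^{-1}$ and $\mu=a(2\pi)^{-3/2}e^{-|v|^2/2}$ with $0\le a<1$. Then (2) holds. For each $1\le p<3$ there are stationary solutions with $h\in\mathcal A^\infty$, $\mu+h\ge0$, $E\ne0$, and $\|h\|_{\mathcal A^p}$ arbitrarily small.

**Theorem 4 (dimension one).** Let $d=1$, and let $W''$ be a finite measure, as it is for $\hat W=\pm(1+k^2)^{-1}$. Suppose that for some $A\geq1$,
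$$\langle v\rangle^j|\mu^{(n)}(v)|\le C_jA^nn!^2\quad\text{for all }j,n .$$
There are $\varepsilon_0,C>0$ with the following property. If $\varepsilon\le\varepsilon_0$ and $\|(\partial_x+\partial_v)^nh_0\|_{L^1}\le\varepsilon A^nn!^2$ for all $n\ge0$, then (1) has a global solution, unique in the class above, with
$$\|\partial_x^n\rho(t)\|_1+\langle t\rangle\|\partial_x^n\rho(t)\|_\infty\le\varepsilon\, C^{n+1}n!^2\langle t\rangle^{-n}\qquad(n\ge0).$$
In particular $\|E(t)\|_\infty\lesssim\varepsilon\langle t\rangle^{-2}$. Set $\zeta(t,v)=\int_0^t\sigma E(\sigma,\sigma v)\,d\sigma=O(\varepsilon\log\langle t\rangle)$. Then $h(t,x+tv-\zeta(t,v),v)$ converges in $L^1_{loc}$.

**Scope.** I assume more about $W$ and $\mu$ than [BMM], namely symbol bounds and Schwartz decay. Theorem 3 shows sharpness for the class of interactions in Theorem 1 by means of an attractive potential. The endpoint $p=d=3$, the best $p$ for $d\geq 4$, and the optimality of Gevrey-2 are not decided here.

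**Method.** For $d=3$, a direct estimate of the quadratic term diverges logarithmically. We gain a power of time from an X-ray estimate, dual to velocity averaging [GLPS]. The proof of Theorem 1 never differentiates the characteristics.

For $d=1$ we use the two-point characteristics of [HRV], together with the concave comparison function and time-dependent Gevrey weights of [W]. The background creates a new logarithmic divergence at top order. We remove it by two opposite integrations by parts.

## 2. Reduction to a fixed point

### The resolvent

Write $(f\star g)(t)=\int_0^tf(t-s)*g(s)\,ds$. Define
$$K(t)=\sum_i\partial_iW*\big(t^{-d}(\partial_i\mu)(\cdot/t)\big),\qquad\text{so that}\qquad\hat K(t,k)=-\hat W(k)|k|^2t\,\hat\mu(kt).$$
Let $G=K+K\star K+\cdots$. This resolvent approach follows [MV, HNR].

**Lemma 1.**

(i) We have $\|G(t)\|_1\lesssim1$ for $t\le1$, and $|\hat G(t,k)|\lesssim_N|k|\langle kt\rangle^{-N}$ for all $t$. For $t\ge1$, $G(t,x)=t^{-d-1}G_t(x/t)$ with $\{G_t\}$ bounded in the Schwartz space.

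(ii) In the setting of Theorem 4 there is $A_1$ such that $t^j\|\partial^jG(t)\|_1\lesssim A_1^jj!^2$ for $t\le1$. For $t\ge1$, $G_t=H_t'$ with $|H_t^{(j)}(x)|\lesssim A_1^jj!^2\langle x\rangle^{-2}$.

*Proof.* Since $\|K(t)\|_1\lesssim1$, the series gives the first bound. In case (ii), put $[f]_t=\sup_jt^j\|\partial^jf\|_1/(A_1^jj!^2)$ with $A_1\ge4A$. Then $[K(t)]_t\lesssim1$. The binomial theorem and $\sum_j\binom nj^{-1}\le3$ give $[f*g]_{t+t'}\le3[f]_t[g]_{t'}$. So the series also converges in these norms for $t\le1$.

Let $a(r)=-wr\hat\mu(r\omega)$, and let $b$ solve $b=a+a*b$ on $\mathbb R_+$. Then $\hat G(t,k)=|k|\,b(|k|t)$ with $(w,\omega)=(\hat W(k),k/|k|)$. These parameters have compact closure $P$, and (2) extends to $P$.

Let $\varrho(r)=\langle r\rangle^Ne^{\lambda\sqrt r}$. In case (i) take $\lambda=0$. In case (ii) take $\lambda>0$ so small that every derivative of $\hat\mu$ is $O(e^{-2\lambda\sqrt{|\xi|}})$. The weight $\varrho$ is submultiplicative and subexponential. Gelfand's theorem [GLS, Ch. 4, §4] states that $\delta_0-a$ is invertible in $\mathbb C\delta_0\oplus L^1(\mathbb R_+,\varrho)$ if its Laplace transform has no zero in $\operatorname{Re}z\ge0$.

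Inversion is smooth, so $b\in L^1(\varrho)$ depends smoothly on $(w,\omega)$ near $P$. Differentiating $b=a+a*b$ shows that every derivative of $b$ in $(r,w,\omega)$ is $O(1/\varrho(r))$, uniformly on $P$. This gives the bound on $\hat G$. It also bounds every derivative of $\hat G_t(\xi)=t\hat G(t,\xi/t)$ by $C|\xi|/\varrho(|\xi|)$ when $|\xi|,t\ge1$.

For $|\xi|\le2$, the function $\theta\mapsto t\hat G(\theta t,\xi/t)$ is the resolvent on $[0,1]$ of the kernel $-\hat W(\xi/t)|\xi|^2\theta\hat\mu(\theta\xi)$. Hence $\hat G_t$ is smooth there, uniformly in $t\ge1$, and $\hat G_t(0)=0$. This proves (i).

For (ii), invert $\hat H_t=\hat G_t/(i\xi)$ and use $\int|\xi|^je^{-\lambda\sqrt{|\xi|}}d\xi\le C^{j+1}j!^2$. ∎

### The map $\mathcal T$

Let $F(t,x)$ be a continuous field, bounded in $L^1\cap W^{1,p}$ uniformly in time, with $p>d$. For $d=1$ take $p=2$. We use the following facts from [DL, CDL].

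- The system $\dot X=V$, $\dot V=F(t,X)$ has a unique measure-preserving flow, defined almost everywhere. We write $\Phi_{s,t}=(X_{s,t},V_{s,t})$ for the map from time $t$ to time $s$.
- Solutions in $L^\infty_{loc}(\mathbb R_+;L^p)$ of the associated transport equation are unique and given by Duhamel's formula.
- If fields obeying a common bound converge locally uniformly, their flows converge locally in measure.

Define
$$h[F](t)=h_0\circ\Phi_{0,t}-\int_0^t(F(s)\cdot\nabla\mu)\circ\Phi_{s,t}\,ds,\qquad L[F,\mu](t)=-\int_0^tF(s,x-(t-s)v)\cdot\nabla\mu(v)\,ds,$$
$$u=h[F]-L[F,\mu],\qquad S=\int u\,dv,\qquad\mathcal TF=-\nabla W*(S+G\star S).$$
Suppose $F=\mathcal TF$, and put $r=S+G\star S$. Then $\int L\,dv=K\star r$ and $r=S+K\star r$. Hence $r=\int h[F]\,dv$, and $h[F]$ solves (1) with $E=F$.

**Lemma 2.** Let $h_0\in L^1$. Let $\mathcal K$ be a nonempty convex set of such fields with a common bound, closed under locally uniform convergence. If $\mathcal T\mathcal K\subset\mathcal K$, then $\mathcal T$ has a fixed point in $\mathcal K$.

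*Proof.* For $\psi\in C_c^\infty(\mathbb R^d)$,
$$\iint\psi(x)\,h[F](t)=\iint h_0\,\psi(X_{t,0})-\int_0^t\!\!\iint F(s,y)\cdot\nabla\mu(w)\,\psi(X_{t,s}(y,w))\,dy\,dw\,ds .$$
Here $|X_{t,s}-y-(t-s)w|\le Ct^2$ and $|\partial_tX_{t,s}|\le|w|+Ct$. By dominated convergence, this expression is equicontinuous in $t$ over $\mathcal K$, and continuous in $F$. The same holds for $L$, hence for $\int\psi S(t)$.

The norm $\|S(t)\|_1$ is locally bounded, so both properties extend to $\psi\in C_0$, and then to $\int\psi\,\mathcal TF(t)$. Bounded sets of $W^{1,p}$ are uniformly Hölder continuous. Thus $\mathcal T$ is continuous for locally uniform convergence and has relatively compact range. The Schauder–Tychonoff theorem applies. ∎

The same argument shows that $\mathcal TF$ is continuous in $(t,x)$ as soon as it is bounded in $W^{1,p}$. So below we only check the bounds defining $\mathcal K$.

### Uniqueness

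This is the classical log-Lipschitz argument. For $j=1,2$ and $x\ne0$ we have $|\nabla^jW(x)|\lesssim|x|^{2-d-j}\langle x\rangle^{-N}$. Take two solutions with $\int|\mu+h|\,dv$ bounded, and let $D(t)=\operatorname{ess\,sup}|X^1_{t,0}-X^2_{t,0}|$. Splitting at $|x-X^1|=2D$ gives
$$|E^1-E^2|(t,x)\le\iint|\mu+h_0|\,|\nabla W(x-X^1)-\nabla W(x-X^2)|\lesssim D\log(2+1/D).$$
Since $D(t)\le\int_0^t(t-s)\|E^1-E^2\|_\infty\, ds$, Osgood's lemma gives $D=0$.

## 3. Proof of Theorem 1

### 3.1 Norms and the linear estimate

Note that $\alpha>2$. Let $\mathcal Q_R$ be the lattice of cubes of side $R$ in $\mathbb R^d$, and set
$$N_t(f)=\langle t\rangle^{-d/p}\int\|f\|_{L^p(B(a,\langle t\rangle))}\,da\approx\langle t\rangle^\alpha\sum_{Q\in\mathcal Q_{\langle t\rangle}}\|f\|_{L^p(Q)} .$$
Hölder's inequality and translation invariance give the following.

- $\|f\|_1+N_0(f)+\langle t\rangle^\alpha\|f\|_p\lesssim N_t(f)$.
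- $N_t(f)\lesssim\langle t\rangle^\alpha\|f\|_p$ if the support of $f$ has diameter $\lesssim\langle t\rangle$.
- $N_t(f*g)\le\|f\|_1N_t(g)$, and $N_t\approx N_s$ if $\langle t\rangle\approx\langle s\rangle$.

Convolution with $\nabla^jW$, $j\le2$, is uniformly bounded for $N_t$. To see this, split $W$ into a compactly supported part and a Schwartz part, and apply Mikhlin's theorem to the first.

Put
$$\|F\|_{X_t}=\sup_{s\le t}\big(N_s(F(s))+N_s(\nabla F(s))\big).$$

**Lemma 3.** If $E=-\nabla W*(S+G\star S)$, then for every $j\ge0$,
$$\|\langle s\rangle^j\nabla^jE\|_{X_t}\lesssim_j\sup_{s\le t}\big(N_s(S)+\langle s\rangle^jN_s(\nabla^jS)\big).$$
Also $N_t(G\star S)\lesssim\log(2+t)\sup_{s\le t}N_s(S)$.

*Proof.* Consider $G(\tau)*S(t-\tau)$. For $\tau\le1$ use $\|G(\tau)\|_1\lesssim1$. For $\tau\ge1$, Lemma 1 gives $N_\tau(\nabla^iG(\tau))\lesssim\tau^{-1-i}$, and we write $\nabla W*G=W*\nabla G$.

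If $1\le\tau\le t/2$, put the $j$ derivatives on $S$ and use $\|\nabla G(\tau)\|_1\lesssim\tau^{-2}$. If $\tau\ge\max(1,t/2)$, put them on $G$ and use $\|S\|_1$. Both resulting integrals in $\tau$ are bounded. For $G\star S$ itself the factor $\tau^{-2}$ becomes $\tau^{-1}$, which gives the logarithm. ∎

Let $\mathcal K=\{F:\|F\|_{X_\infty}\le\delta\}$ with $\delta$ small, and fix $F\in\mathcal K$. Then $\|F(t)\|_\infty\lesssim\delta\langle t\rangle^{-\alpha}$, so $\int_0^\infty\langle t\rangle\|F\|_\infty dt\le1$. Consequently, along each trajectory,
$$V\text{ and }Z=X-tV\text{ vary by at most }1,\qquad|X_{\sigma,t}(x,v)-x+(t-\sigma)v|\le1\quad(\sigma\le t). \tag{3}$$
The function $u$ solves
$$(\partial_t+v\cdot\nabla_x+F\cdot\nabla_v)u=\mathcal R:=-F\cdot\nabla_vL[F,\mu],\qquad u(0)=h_0. \tag{4}$$
With $\mathcal P_{\sigma,t}H=\int|H|\circ\Phi_{\sigma,t}\,dv$, we therefore have
$$|S(t)|\le\mathcal P_{0,t}h_0+\int_0^t\mathcal P_{\sigma,t}\mathcal R(\sigma)\,d\sigma. \tag{5}$$

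### 3.2 Dispersion and an X-ray estimate

Let $1\le R\le\langle\sigma\rangle$. Call $H(x,v)$ an *$R$-atom at time $\sigma$* if, on its support, $x-\sigma v$ ranges over a set of diameter $\lesssim R$ and $v$ over a set of diameter $\lesssim1$. Put
$$m^*(x)=\sup_{|y-x|\le1}|m(y)|,\qquad\Theta=\big(\langle t\rangle/(t-\sigma)\big)^{d/p}.$$

**Lemma 4.** For such an atom, $t>\sigma$, and any function $m(x)$,
$$N_t(\mathcal P_{\sigma,t}H)\lesssim R^\alpha\|H\|_p,\qquad N_t\big(\mathcal P_{\sigma,t}(mH)\big)\lesssim R^{\alpha-d/p}\,\Theta\,\|m^*\|_p\|H\|_p .$$

*Proof.* By (3), both functions are supported in a ball of radius $\lesssim\langle t\rangle$. For fixed $x$, the velocities that contribute lie in a set $A_x$ with $|A_x|\lesssim(R/\langle t\rangle)^d$. Hölder's inequality and (3) give
$$\mathcal P_{\sigma,t}H(x)\le|A_x|^{1-1/p}\|H\circ\Phi_{\sigma,t}(x,\cdot)\|_p,$$
$$\mathcal P_{\sigma,t}(mH)(x)\le|A_x|^{1-2/p}(t-\sigma)^{-d/p}\|m^*\|_p\|H\circ\Phi_{\sigma,t}(x,\cdot)\|_p .$$
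Take $L^p_x$ norms, use that $\Phi$ preserves measure, and multiply by $\langle t\rangle^\alpha$. ∎

Summing over unit cubes, and using the bound on $|A_x|$ for the second estimate, we get
$$N_t(\mathcal P_{0,t}h_0)\lesssim\|h_0\|_{\mathcal A^p},\qquad\|\mathcal P_{0,t}h_0\|_\infty\lesssim\langle t\rangle^{-d}\|h_0\|_{\mathcal A^\infty}. \tag{6}$$

**Lemma 5.** Let $I$ be an interval of length at most $T$, and let $Q'$ be a unit cube. Then
$$\Big\|\int_I\nabla f(s,z+sv)\,ds\Big\|_{L^p(\mathbb R^d_z\times Q'_v)}\lesssim T^{1-1/p}\sup_{s\in I}\|f(s)\|_{W^{1,p}} .$$

*Proof.* Let $P_\lambda$, $\lambda\in2^{\mathbb Z}$, be the Littlewood–Paley projections. Put $U_\lambda g=\int_IP_\lambda g(s,z+sv)\,ds$. Plancherel's theorem in the component of $v$ along $k$ gives
$$\int_{Q'}\Big|\int_I\hat g(s,k)e^{isk\cdot v}ds\Big|^2dv\lesssim|k|^{-1}\int_I|\hat g(s,k)|^2ds .$$
So $U_\lambda$ has norm $\lesssim\lambda^{-1/2}$ from $L^2$ to $L^2$. It has norm $\lesssim T$ from $L^\infty$ to $L^\infty$. By interpolation, its norm on $L^p$ is $\lesssim\lambda^{-1/p}T^{1-2/p}$. Hence
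$$\|U_\lambda\nabla f\|_p\lesssim\lambda^{-1/p}\min(\lambda,1)\,T^{1-1/p}\sup_s\|f(s)\|_{W^{1,p}},$$
and this is summable in $\lambda$. ∎

### 3.3 The bilinear estimate

Fix $\eta=1/(2pd)$ and $c=(1-d/p)\min(\eta,\alpha-2)>0$. Put $\Omega(t,\sigma)=\langle\sigma\rangle^{-1-c}\Theta$. Since $d/p<1$,
$$\int_T^t\Omega(t,\sigma)\,d\sigma\lesssim\langle T\rangle^{-c}\qquad(0\le T\le t). \tag{7}$$

**Proposition 6.** For any fields $F_1,F_2$ and any Schwartz function $\nu(v)$,
$$N_t\Big(\mathcal P_{\sigma,t}\big(F_1(\sigma)\cdot\nabla_vL[F_2,\nu](\sigma)\big)\Big)\lesssim_\nu\Omega(t,\sigma)\,\|F_1\|_{X_\sigma}\|F_2\|_{X_\sigma}.$$

*Proof.* Normalize both norms to $1$. By Sobolev embedding on unit balls,
$$\|F_1(\sigma)^*\|_p\le\sum_{Q\in\mathcal Q_{\langle\sigma\rangle}}\|(1_QF_1(\sigma))^*\|_p\lesssim\langle\sigma\rangle^{-\alpha}. \tag{8}$$
With $z=x-\sigma v$,
$$\partial_{v_i}L=\int_0^\sigma\big[(\sigma-s)\,\partial_iF_2(s,z+sv)\cdot\nabla\nu-F_2(s,z+sv)\cdot\nabla\partial_i\nu\big]\,ds .$$
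Split this integral at $s_*$, where $\langle s_*\rangle=\langle\sigma\rangle^{1-\eta}$.

*Early times.* Fix $s\le s_*$. Restrict the integrand to $z+sv\in Q$ and $v\in Q'$, with $Q\in\mathcal Q_{\langle s\rangle}$ and $Q'\in\mathcal Q_1$. The pieces $H$ are $\langle s\rangle$-atoms at time $\sigma$, and $\sum\langle s\rangle^\alpha\|H\|_p\lesssim\langle\sigma\rangle$. By Lemma 4 and (8), the early times contribute at most
$$C\Theta\langle\sigma\rangle^{1-\alpha}\int_0^{s_*}\langle s\rangle^{-d/p}ds\lesssim\Theta\langle\sigma\rangle^{2-d-\eta(1-d/p)} .$$

*Late times.* Let $H$ be the whole integral over $[s_*,\sigma]$. Apply Lemma 5 to its first term and Minkowski's inequality to its second. This gives
$$\sum_{Q'\in\mathcal Q_1}\|H\|_{L^p(\mathbb R^d\times Q')}\lesssim\langle\sigma\rangle^{2-1/p}\langle s_*\rangle^{-\alpha}.$$
For $Q\in\mathcal Q_{\langle\sigma\rangle}$, the function $1_{Q\times Q'}H$ is a $\langle\sigma\rangle$-atom. Apply Lemma 4 with $m=1_QF_1(\sigma)$, and sum using (8). The late times contribute at most
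$$C\Theta\langle\sigma\rangle^{\alpha-d/p}\langle\sigma\rangle^{-\alpha}\langle\sigma\rangle^{2-1/p-\alpha(1-\eta)}=C\Theta\langle\sigma\rangle^{2-d-1/p+\alpha\eta}.$$

Since $d\ge3$ and $\alpha\eta\le1/(2p)$, both exponents are at most $-1-c$. ∎

By (5)–(7) and Proposition 6, $N_t(S(t))\lesssim\varepsilon+\delta^2$. Lemma 3 gives $\|\mathcal TF\|_{X_\infty}\le C(\varepsilon+\delta^2)$. Take $\delta=2C\varepsilon$ with $\varepsilon$ small. Lemma 2 then produces a solution.

The bounds on $E$ and $\rho$ follow from Lemma 3. Also $\|h(t)\|_p\le\|h_0\|_p+C\int_0^\infty\|E\|_p\,ds\lesssim\varepsilon$. If $h_0\in\mathcal A^\infty$, then (3) and (6) put the solution in the uniqueness class.

### 3.4 Scattering

We use the logarithmic functional of [CDL] with a time-dependent metric. Given $(z,v)$ and $t_1<t_2$, consider the two trajectories passing through $(z+t_iv,v)$ at time $t_i$. Write $\Delta$ for differences between them, and put
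$$y(\tau)=|\Delta Z|+\langle\tau\rangle|\Delta V|\ge|\Delta X| .$$
The decay of $E$ gives $y(t_1)\le r:=\langle t_1\rangle^{2-\alpha}$.

Let $\mathcal M$ be the Hardy–Littlewood maximal operator. The standard inequality $|E(a)-E(b)|\lesssim|a-b|\,(\mathcal M\nabla E(a)+\mathcal M\nabla E(b))$ yields
$$-y'\lesssim\langle\tau\rangle\big(\mathcal M\nabla E(\tau,X^1)+\mathcal M\nabla E(\tau,X^2)\big)\,y .$$
Integrate in time and over $(z,v)$ in a bounded set $B$. By (3), preservation of measure and the maximal theorem, for $s\le t_1$,
$$\int_B\log\big(1+y(s)/r\big)\lesssim_B1+\int_0^\infty\langle\tau\rangle\|\nabla E(\tau)\|_p\,d\tau\lesssim1 .$$
As $t_1\to\infty$ we have $r\to0$. So for each $s$, $\Phi_{s,t}(z+tv,v)$ converges locally in measure as $t\to\infty$.

These maps preserve measure and stay within a bounded distance of the shear $(z+sv,v)$. Composition with them is therefore bounded on $\mathcal A^p$, uniformly in $t$. By density of $C_c$,
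$$H\circ\Phi_{s,t}(z+tv,v)\ \text{ converges in }\mathcal A^p\text{ for every }H\in\mathcal A^p. \tag{9}$$
Apply (9) to the formula for $h[E]$. Since $\int_0^\infty\|E\|_p\,ds<\infty$, dominated convergence gives scattering in $L^p$.

It remains to prove $t^\alpha\|E\|_{W^{1,p}}\to0$. Fix $\theta>0$, and restart (4) at a time $T$ with $\langle T\rangle^{-c}\le\theta$. By (7), the source after time $T$ contributes $O(\theta)$ to $N_t(S)$.

We have $u(T)\in\mathcal A^p$. By (9), for all large $t$ the function $u(T)\circ\Phi_{T,t}(z+tv,v)$ is within $\theta$ in $\mathcal A^p$ of a fixed $g\in C_c^\infty$. Let $S_g=\int g(x-tv,v)\,dv$. Then (6), for the free flow, gives
$$N_t(S-S_g)\lesssim\theta,\qquad N_t(\nabla S_g)\lesssim_g1/t .$$
Hence $N_t(\nabla^jW*S(t))\to0$ for $j=1,2$.

In the proof of Lemma 3, the times $\tau\le\tau_0$ therefore contribute $o(1)$, while the times $\tau\ge\tau_0$ contribute $O(1/\tau_0)$. Thus $N_t(E)+N_t(\nabla E)\to0$. This completes the proof of Theorem 1. ∎

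## 4. Proof of Theorem 2

Sobolev embedding gives $h_0\in\mathcal A^\infty$. We find a constant $a$ and bounded increasing functions $b,b_1,\dots,b_n\ge1$ such that $\mathcal T$ preserves the subset of $\mathcal K$ defined by:

- **(a)** $\|P_\lambda\nabla F(t)\|_\infty\le a\langle t\rangle^{-2-c}$ for all $\lambda\ge1$;
- **(b)** $\|\nabla F\|_{X_t}\le b(t)$;
- **(c)** $\|\langle s\rangle^j\nabla^jF\|_{X_t}\le b_j(t)$ for $1\le j\le n$.

By Lemma 2 and uniqueness, the field of Theorem 1 then lies in this set. Its members belong to $W^{n+1,p}\subset C^n$, which justifies the differentiations below.

**Step (a).** We have $|X_{s,t}-x+(t-s)v|+|V_{s,t}-v|\le\langle s\rangle^{2-\alpha}$. Put $F^\sharp(s,x)=\|F(s)\|_{W^{1,p}(B(x,1))}$. By Morrey's inequality, the time integrands in $h[F]$ and $L$ differ by at most
$$C\langle s\rangle^{-c}\langle v\rangle^{-d-1}F^\sharp(s,x-(t-s)v).$$
Here $\|F^\sharp\|_1\lesssim1$ and $\|F^\sharp\|_p\lesssim\langle s\rangle^{-\alpha}$. Together with (6), this gives
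$$\|S(t)\|_\infty\lesssim\langle t\rangle^{-d}+\int_0^t\langle s\rangle^{-c}\min\big((t-s)^{-d},(t-s)^{-d/p}\langle s\rangle^{-\alpha}\big)\,ds\lesssim\langle t\rangle^{1-d-c}.$$
For $\lambda\ge1$ we have $\|P_\lambda\nabla^2W\|_1\lesssim1$ and $\|P_\lambda\nabla^2W*G(\tau)\|_1\lesssim\langle\tau\rangle^{-3}$. So $\mathcal TF$ satisfies (a), for a suitable $a$, whenever $F\in\mathcal K$.

**Step (b).** From (a), (b) and Bernstein's inequality,
$$\|\nabla F\|_\infty\lesssim\|\nabla F\|_p+\sum_{\lambda\ge1}\min\big(a\langle t\rangle^{-2-c},\ \lambda^{d/p-1}\langle t\rangle^{-\alpha}b\big)\lesssim_a\langle t\rangle^{-2-c}\log(2+b).$$

As in [Sm], let $\Gamma$ denote the components of $\nabla_x$ and of $\mathcal Z=t\nabla_x+\nabla_v$. They commute with free transport, and
$$\Gamma L[F,\mu]=L[\Gamma F,\mu]+L[F,\Gamma\mu].$$
Thus $\Gamma u$ solves (4) with source $\Gamma\mathcal R-\Gamma F\cdot\nabla_vu$.

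Let $y=|\nabla_xu|+\langle t\rangle^{-1}|\mathcal Zu|$, so that $|\nabla_vu|\le\langle t\rangle y$. Along trajectories,
$$y'\le\Lambda'y+|\nabla_x\mathcal R|+\langle t\rangle^{-1}|\mathcal Z\mathcal R|,\qquad\Lambda(t):=C_a\int_0^t\langle\sigma\rangle^{-1-c}\log(2+b(\sigma))\,d\sigma .$$
Gronwall's inequality, (6), (7) and Proposition 6 give, for $\sigma\le t$,
$$N_t(\mathcal P_{\sigma,t}\,y(\sigma))\le Ce^{\Lambda(t)}\Big(\|\nabla_{x,v}h_0\|_{\mathcal A^p}+\delta\sup_{s\le t}e^{-\Lambda(s)}b(s)\Big), \tag{10}$$
where $C$ depends only on $d,p,W,\mu$. Since $|\nabla S|\le\int y\,dv$, Lemma 3 bounds $\|\nabla\mathcal TF\|_{X_t}$ by an expression of the same form.

Define $b$ by $b=Be^\Lambda$. This is the equation $(\log b)'=C_a\langle t\rangle^{-1-c}\log(2+b)$, whose solutions are bounded. If $2C\delta\le1$ and $B$ is large, (b) is preserved.

**Step (c).** Suppose $b_1,\dots,b_{j-1}$ have been chosen. Constants may depend on them and on $b$, but not on $b_j$. Let $U=\sum_{1\le|\beta|\le j}|\Gamma^\beta u|$.

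Commuting $\Gamma^\beta$ with (4) produces the terms $\Gamma^{\beta'}F\cdot\nabla_v\Gamma^{\beta-\beta'}u$ with $\beta'\ne0$. Such a term is $\lesssim\langle t\rangle^{1-\alpha}U$ if $\beta'\ne\beta$, and $\lesssim\langle t\rangle^{1-\alpha}b_jy$ if $\beta'=\beta$. Each bilinear term of $\Gamma^\beta\mathcal R$ has at most one factor of order $j$. Gronwall's inequality, (6), (10) and Proposition 6 yield
$$\langle t\rangle^jN_t(\nabla^jS)\lesssim N_t\Big(\int U\,dv\Big)\lesssim1+\int_0^t\Omega\, b_j\,d\sigma\lesssim1+\Big(\int_0^t\langle\sigma\rangle^{-1-c}b_j^{\,q}\,d\sigma\Big)^{1/q}.$$
The last step is Hölder's inequality, with $q$ so large that $q'd/p<1$.

Take $b_j=B_j\exp\big(B_j\int_0^t\langle\sigma\rangle^{-1-c}d\sigma\big)$. The right side is then $\lesssim1+B_j^{-1/q}b_j(t)$. By Lemma 3, (c) is preserved when $B_j$ is large.

**Conclusion.** For the solution, $\langle t\rangle^j\|\nabla^jS\|_1\lesssim1$ for $j\le n$. Hence $|\hat S|\lesssim\langle k,kt\rangle^{-n}$. The bound on $\hat G$ in Lemma 1 transfers this estimate to $\hat\rho$. Integration in $k$ gives, for $j\le n-d-2$,
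$$\|\nabla^jE\|_\infty\lesssim\langle t\rangle^{-d-1-j},\qquad\|\nabla^jE\|_2\lesssim\langle t\rangle^{-d/2-1-j}.$$
The function $g=h(t,z+tv,v)$ solves
$$\partial_tg+E(t,z+tv)\cdot(\nabla_v-t\nabla_z)g=-E(t,z+tv)\cdot\nabla\mu .$$
Together with their derivatives up to order $n-d-2$, the coefficients are $O(\langle t\rangle^{-d})$ in $L^\infty$, and the source is $O(\langle t\rangle^{-1-d/2})$ in weighted $L^2$. The usual energy estimate bounds $g$ at that order. One order lower, the equation gives $\partial_tg=O(\langle t\rangle^{-1-d/2})$. Integrating from $t$ to $\infty$ finishes the proof. ∎

## 5. Proof of Theorem 3

The term added to $1$ in (2) has modulus at most $a\int_0^\infty re^{-r^2/2}dr=a<1$. So (2) holds.

The equation $(1-a)\Psi-\Delta\Psi=\Psi^2/2$ on $\mathbb R^3$ has a smooth, positive, exponentially decaying solution [BL]. For small $\lambda>0$, put $\psi=\lambda^2\Psi$ and $Y=\psi(x)-|v|^2/2$. With $\Gamma$ now denoting Euler's function, define
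$$f=(2\pi)^{-3/2}\Big[ae^Y+\lambda^{-2}\frac{Y_+^{1/2}}{\Gamma(3/2)}-a\sum_{j\ge2}\frac{Y_+^{j-3/2}}{\Gamma(j-1/2)}\Big].$$
This function is nonnegative for small $\lambda$. We have
$$\int Y_+^{j-3/2}dv=(2\pi)^{3/2}\,\Gamma(j-\tfrac12)\,\psi^j/j!,$$
and therefore
$$\int(f-\mu)\,dv=a(e^\psi-1)+\tfrac12\lambda^{-2}\psi^2-a(e^\psi-1-\psi)=(1-\Delta)\psi .$$
Thus $E=\nabla\psi\ne0$. The quantity $Y$ is conserved along characteristics, so $f$ is stationary. Finally,
$$|f-\mu|\lesssim\lambda^2\Psi e^{-|v|^2/2}+\lambda^{-1}\Psi^{1/2}1_{|v|\le C\lambda}.$$
Hence $\|f-\mu\|_{\mathcal A^p}\lesssim\lambda^2+\lambda^{3/p-1}$, which tends to $0$ for $p<3$. ∎

## 6. Proof of Theorem 4

Shift time so that the data are given at $t=1$, and extend all fields by zero to $0\le t<1$. The $h_0$ term of $h[F]$ is then the transport from time $0$ of $\tilde h(y,v)=h_0(y+v,v)$. By hypothesis, $\|\partial_v^n\tilde h\|_1\le\varepsilon A^nn!^2$.

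### 6.1 Weights

Fix $\Lambda=4\max(A,A_1)$. Constants may depend on $\Lambda$, but never on orders of differentiation, on times, or on $\varepsilon,\delta$. Put
$$\gamma(t)=t+\sqrt t,\qquad m_j(t)=\Lambda j\exp\frac{\sqrt t}{j+\sqrt t},$$
$$\Pi_n=m_1\cdots m_n,\qquad M_n=n!\,\Pi_n,\qquad\kappa_n(t)=\frac{(n+1)^2}t .$$
The numbers $m_j(t)$ increase in $j$ and in $t$, and $\Lambda j\le m_j\le e\Lambda j$. In particular $M_{n+1}\approx\gamma\kappa_nM_n$ for $t\ge1$.

**Lemma 7.** Let $t\ge1$.

(a) We have $\binom njM_jM_{n-j}=c_{nj}M_n$ with $c_{nj}\lesssim(n+1)^{-\min(j,n-j,6)}$. In particular $\sum_jc_{nj}\lesssim1$.

(b) We have $\displaystyle\int_1^t\frac{t-\sigma}t\min(1,\kappa_n(\sigma)^2)\,M_n(\sigma)\,d\sigma\lesssim M_n(t)$.

(c) Let $\theta\le1$. Suppose $|u'|\le1$ and $|u^{(j)}|\le\theta M_j$ for $2\le j\le n$. Then
$$|(f\circ u)^{(n)}-f^{(n)}(u)(u')^n|\le\sum_{1\le k<n}b_{nk}|f^{(k)}(u)|,$$
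where the $b_{nk}$ do not depend on $f$ or $u$, and $\sum_kb_{nk}M_k\lesssim\theta M_n$.

*Proof.* (a) For $j\le n/2$, $c_{nj}=\prod_{i\le j}m_i/m_{n-j+i}$. Each factor is at most $1$, and those with $i\le6$ are $\lesssim1/(n+1)$.

(b) The case $n=0$ is clear. For $n\ge1$ we use a convexity argument from [W]. Let
$$a=\frac{M_n'}{M_n}=\sum_{j\le n}\frac j{2\sqrt\sigma(j+\sqrt\sigma)^2}.$$
Then $a\gtrsim\sigma^{-1/2}\min(1,\kappa_n)$ and $\sigma a'\ge-\frac32a$. Therefore
$$(\sigma M_n)''=(2a+\sigma a'+\sigma a^2)M_n\gtrsim\min(1,\kappa_n^2)M_n .$$
Taylor's formula gives $\int_1^t(t-\sigma)(\sigma M_n)''d\sigma\le tM_n(t)$.

(c) By Faà di Bruno's formula we may take
$$b_{nk}M_k=n!\,\Pi_k\sum_{l=1}^k\binom kl\theta^l\sum_{\substack{p_1+\dots+p_l=n-k\\p_i\ge1}}\ \prod_i\Pi_{p_i+1}.$$
We have $\binom kl\Pi_k\le\Pi_{k+l}/l!$ and $k+l+\sum(p_i-1)=n$. If $k+l\ge4$, monotonicity of $m_j$ gives $\Pi_n\ge\Pi_{k+l}\prod_i(m_5\cdots m_{p_i+3})$. Hence
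$$\Pi_{k+l}\prod_i\Pi_{p_i+1}\le\Pi_n\prod_i\frac{\Pi_4}{m_{p_i+2}m_{p_i+3}}\le\Pi_n\prod_i\frac C{p_i^2}.$$
These terms sum to at most $M_n\sum_{l\ge1}(C'\theta)^l/l!\lesssim\theta M_n$. The two remaining terms, $(k,l)=(1,1)$ and $(2,1)$, are each $\lesssim\theta M_n$. ∎

When $|u'|\le r$, we apply (c) to $u/r$. This replaces $f^{(k)}$ by $r^kf^{(k)}$.

Define
$$|f|_t=\|f\|_1+t\|f\|_\infty,\qquad\|f\|_Y=\sup_{n\ge0,\ t\ge1}\frac{\gamma(t)^n|\partial^nf(t)|_t}{M_n(t)}.$$
Considering $s\le t/2$ and $s\ge t/2$ separately gives the dispersive estimate
$$\Big|\int|f|(x-(t-s)v)\,\langle v\rangle^{-2}dv\Big|_t\lesssim|f|_s\qquad(1\le s\le t). \tag{11}$$

Let $\mathcal K$ be the set of continuous fields $F=-\partial\phi$ with $\|\phi\|_Y+\|\partial^2\phi\|_Y\le\delta$. It is convex, and it is closed by Arzelà–Ascoli and Fatou's lemma. We shall prove
$$\|G\star S\|_Y\lesssim\|S\|_Y,\qquad\text{and}\qquad\|S\|_Y\lesssim\varepsilon+\delta^2\quad\text{for }F\in\mathcal K. \tag{12}$$
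Both $W$ and $W''$ are finite measures. So (12) gives $\mathcal T\mathcal K\subset\mathcal K$ with $\delta=C\varepsilon$, and Lemma 2 yields a solution with the asserted decay.

### 6.2 The linear estimate

Let $\|S\|_Y\le1$ and $\tau=t-s$, and write $M_j=M_j(t)$. Since $\gamma(t)\le2\tau+\gamma(s)$, it suffices to bound $\sum_j\int_1^t T_j\,ds$ by $CM_n$, where
$$T_j=\binom nj(2\tau)^j\gamma(s)^i\,|\partial^n(G(\tau)*S(s))|_t,\qquad i=n-j .$$
For $\tau\le1$, Lemma 1(ii) gives $T_j\lesssim c_{nj}M_n$.

For $\tau\ge1$ and $l\in\{-1,0,1\}$, Lemma 1(ii) and (11) give
$$(2\tau)^j|\partial^{j+l}G(\tau)*f|_t\lesssim M_j\tau^{-1-l}|f|_s .$$
Here $\partial^{-1}G$ is defined through $H_\tau$. Putting $j+l$ derivatives on $G$ and the rest on $S$, we get
$$T_j\lesssim c_{nj}M_n\min\big(\kappa_i(s),\ \tau^{-1},\ \tau^{-2}\kappa_i(s)^{-1}\big),$$
with the last entry omitted if $i=0$.

The integral of this minimum is bounded. For $s\le t/2$, use $\tau^{-1}$. For $s\ge t/2$ we have $\kappa_i(s)\approx\kappa_i(t)$. Then use $\int_0^\infty\min(\kappa,\tau^{-2}\kappa^{-1})\,d\tau=2$ if $i\ge1$, and $\kappa_0(t)=1/t$ if $i=0$. Summing over $j$ proves the first half of (12).

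### 6.3 Characteristics

Fix $F\in\mathcal K$, and let $e_n(\sigma)=\delta M_n(\sigma)\min(1,\kappa_n(\sigma)^2)/\sigma$. The definition of $\mathcal K$ gives, at each time $\sigma\geq1$,
$$\gamma^n|\partial^nF|_\sigma\lesssim\delta M_n\min(\kappa_n,\kappa_n^{-1}),\qquad\gamma^n\|\partial^{n+1+l}F\|_\infty\lesssim\kappa_n^{\,l}e_n\quad(l=-1,0,1). \tag{13}$$
In particular $\|\partial^jF(\sigma)\|_\infty\lesssim\delta\sigma^{-2-j}$ for $j\le2$.

Fix $t\ge1$ and $s\in\{0\}\cup[1,t)$. From now on $M_n=M_n(t)$. Put
$$w_n=\min\big(1,(n+1)^4/\langle s\rangle\big),\qquad d\nu=\frac{\sigma(t-\sigma)}t\,d\sigma\ \text{ on }[\max(s,1),t].$$
Lemma 7(b) and direct integration of $\kappa_n^2$ give
$$\int e_n\,d\nu\lesssim\delta w_nM_n. \tag{14}$$

Let $X$ be the trajectory with $X(s)=y$ and $X(t)=x$. With $v=(x-y)/(t-s)$, it solves
$$X(\tau)=y+(\tau-s)v-\int_s^t\mathcal G(\tau,\sigma)F(\sigma,X(\sigma))\,d\sigma,\qquad\mathcal G=\frac{(\min(\tau,\sigma)-s)(t-\max(\tau,\sigma))}{t-s}. \tag{15}$$
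This is a contraction, so $X$ is unique and smooth in $(x,y)$. Put
$$\beta(\sigma)=\frac{t-\sigma}{t-s},\qquad\omega(\sigma)=(\sigma-s)\beta(\sigma),\qquad q(\sigma)=\partial F(\sigma,X(\sigma)).$$
The Green function satisfies
$$\mathcal G\,\frac{\gamma(\sigma)}{\gamma(\tau)}\le\frac{2\sigma(t-\sigma)}t\ \ (\sigma\ge1),\qquad\mathcal G\,\frac{\sigma-s}{\tau-s}\le\omega(\sigma)\le\frac{\sigma(t-\sigma)}t,\qquad\mathcal G\le\sigma\beta(\tau). \tag{16}$$

Let
$$V=X'(s)=v+U,\qquad U=-\int_s^t\beta F(\sigma,X)\,d\sigma,\qquad J=(t-s)\,\partial_xV .$$
For fixed $x$, the map $y\mapsto X'(t)$ is a bijection, because the two-point problem is uniquely solvable. The Wronskian of $\partial_xX$ and $\partial_yX$ is constant, so $\partial_yX'(t)=-\partial_xV$. We show below that $J=1+O(\delta)$. Changing variables therefore gives, with $y=x-(t-s)v$,
$$S(t,x)=\int\tilde h(y,V)J\,dv\,\Big|_{s=0}-\int_1^t\!\!\int F(s,y)\,\Xi\;dv\,ds,\qquad\Xi=\mu'(V)J-\mu'(v). \tag{17}$$

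Let $D=\gamma(t)\partial_x+\gamma(s)\partial_y$. Viewing the inner integrals in (17) as integrals in $y$, we see that $\gamma(t)\partial_x$ acts on the integrands as $D$. The quantity $Dv$ is a constant in $[1,2]$.

We write $f=\mathcal O(a_n)$ if $|D^nf|\lesssim a_nM_n$ for all $n\ge0$. Products are estimated with Leibniz' rule, Lemma 7(a), and two consequences of that lemma:
$$\sum_jc_{nj}w_jw_{n-j}\lesssim\langle s\rangle^{-1},\qquad\sum_{j\ge1}c_{nj}w_{n-j}\lesssim\frac{w_n}{n+1}+\langle s\rangle^{-1}. \tag{18}$$

**Lemma 8.** For small $\delta$ the following hold.

1. $|DX(\tau)|\le\gamma(\tau)$.
2. $\int\|D^nq-\partial^{n+1}F(\sigma,X)(DX)^n\|_\infty\,d\nu\lesssim\delta\langle s\rangle^{-1/2}M_n$.
3. $J-1=\mathcal O(\delta w_n)$, and $J-1+\int_s^t\omega q\,d\sigma=\mathcal O(\delta\langle s\rangle^{-1})$.
4. $U=\mathcal O(\delta w_n)$. If $s\le t/2$, then also $U=\mathcal O(\delta\langle s\rangle^{-1/2})$.
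5. $\partial_yX(\tau)\approx\beta(\tau)$, and $|\partial_y^2X(\tau)|+|\partial_yDX(\tau)|\lesssim\beta(\tau)/\langle s\rangle$.

*Proof.* (1) Let $\ell$ be the chord of $\gamma$ over $[s,t]$. Then
$$DX=\ell-\int\mathcal G\,q\,DX\,d\sigma,\qquad\gamma=\ell+\int\mathcal G\,|\gamma''|\,d\sigma. \tag{19}$$
Since $|q|\gamma\le|\gamma''|$, the contraction defining $DX$ preserves the set of functions bounded by $\gamma$.

(2) Put $x_j=\sup_\tau\|D^jX(\tau)\|_\infty/\gamma(\tau)$ and $q_j=\int\|D^jq\|_\infty\,d\nu$. We claim that
$$q_n\lesssim\delta w_nM_n\quad(n\ge0),\qquad x_{n+1}\lesssim\delta w_nM_n\quad(n\ge1). \tag{20}$$
Suppose $x_{j+1}\le M_j$ for $0\le j<n$. Lemma 7(c) with $\theta=1$, together with (13) and (14), gives the bound on $q_j$ for $j\le n$. Apply $D^n$ to (19) and use (16):
$$x_{n+1}\le2\sum_{j=0}^n\binom njq_jx_{n+1-j}\le C\delta x_{n+1}+C\delta w_nM_n .$$
For small $\delta$ this closes the induction and proves (20).

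Now observe that
$$w_{j-1}M_{j-1}\lesssim j^{-2}w_{j-1}M_j\lesssim\langle s\rangle^{-1/2}M_j. \tag{21}$$
So Lemma 7(c) applies again with $\theta=\langle s\rangle^{-1/2}$. This gives (2).

(3) The function $\pi(\tau)=(t-s)\partial_xX(\tau)/(\tau-s)$ solves
$$\pi(\tau)=1-\int\mathcal G\,\frac{\sigma-s}{\tau-s}\,q\,\pi\,d\sigma,\qquad J=\pi(s).$$
Expand $J$ in its Neumann series. The linear term is $-\int\omega q\,d\sigma$. By (16), the derivatives of the $l$-th term are bounded by the $l$-fold binomial convolution of the sequence $(q_n)$. For $l\ge2$, (18) and (20) bound this by $(C\delta)^l\langle s\rangle^{-1}M_n$. Summing over $l$ proves (3).

(4) By (13), $\int_s^t\gamma^k\|\partial^kF\|_\infty d\sigma\lesssim\delta w_kM_k$. Lemma 7(c) then gives the first claim. If $s\le t/2$, then $\beta\gamma\,d\sigma\le4\,d\nu$ for $\sigma\geq1$. Since $DU=-\int\beta q\,DX\,d\sigma$, (20) gives $|D^{n+1}U|\lesssim\delta w_nM_n$. Now use (21).

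(5) Differentiate (15) and (19) in $y$. Use $\mathcal G\le\sigma\beta(\tau)$, $|\partial F|\lesssim\delta\sigma^{-3}$, $|\partial^2F|\lesssim\delta\sigma^{-4}$ and $|DX|\le\gamma$. This gives $|\partial_yX-\beta|\lesssim\delta\beta$, $|\partial_y^2X|\lesssim\delta\beta\langle s\rangle^{-2}$ and $|\partial_yDX|\lesssim\delta\beta\langle s\rangle^{-1}$. ∎

### 6.4 The initial datum

Here $s=0$, so $D$ does not act on $y$. Since $\partial_xV\approx1/t$, every $f(y,v)$ satisfies
$$\Big|\int|f(y,V)|\,dv\Big|_t\lesssim\|f\|_1+\|f\|_{L^1_yL^\infty_v}\le\|f\|_1+\|\partial_vf\|_1 .$$
For $f=\partial_v^k\tilde h$, the right side is $\lesssim\varepsilon3^{-k}M_k$. Moreover $|DV|\le3$, $|D^jV|\le M_j$ for $j\ge2$, and $J=\mathcal O(1)$. By Lemma 7(a) and (c), the first term of (17) has $Y$-norm $\lesssim\varepsilon$.

The case $k=0$ also shows that the solution lies in the uniqueness class.

### 6.5 The reaction of the background

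Write
$$\Xi=JU\int_0^1\mu''(v+\vartheta U)\,d\vartheta+\mu'(v)(J-1).$$
Lemma 7(c) shows that $\mu'(v)$ and $\mu''(v+\vartheta U)$ are $\mathcal O(\langle v\rangle^{-2})$. Hence $\Xi=\mathcal O(\delta w_n\langle v\rangle^{-2})$. For $1\le s\le t/2$, Lemma 8(2)–(4) and (18) give the finer formula
$$D^n\Xi=-\mu'(v)\int_s^t\omega\,\partial^{n+1}F(\sigma,X)(DX)^n\,d\sigma+r_n,\qquad|r_n|\lesssim\frac{\delta M_n}{\langle v\rangle^2}\Big(s^{-1/2}+\frac{w_n}{n+1}\Big). \tag{22}$$

Apply $D^n$ to $F(s,y)\,\Xi$. Suppose $j$ derivatives fall on $F$ and $i=n-j$ fall on $\Xi$. By (11) and (13), the contribution to $\gamma(t)^n|\partial^nS|_t$ is $\lesssim\delta^2M_nc_{nj}I_{ji}$, where
$$I_{ji}=\int_1^\infty\min\big(\kappa_j(s),\kappa_j(s)^{-1}\big)\,w_i\,ds\lesssim\min\big((i+1)^4,\ (j+1)^2\log(i+2)\big).$$
Use the first bound for $j\ge n/2$ and the second for $1\le j<n/2$. By Lemma 7(a), all these terms sum to $O(\delta^2M_n)$.

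Only the case $j=0$, $n\ge1$ remains, where the preceding bound loses $\log n$. We have $|F(s)|_s\lesssim\delta/s$. So the times $s\ge t/2$ contribute $O(\delta^2M_n)$. So does the remainder $r_n$ in (22), because $\int_1^\infty w_n\,ds/s\lesssim\log(n+2)$.

We are left with $\int_1^{t/2}\!\int_s^t\omega\,|I|_t\,d\sigma\,ds$, where
$$I=\int F(s,y)\,\mu'(v)\,\partial^{n+1}F(\sigma,X(\sigma))\,(DX(\sigma))^n\,dv .$$
Put $\lambda=\kappa_n(\sigma)(t-\sigma)/t$. This number does not depend on $s$, and $\lambda\approx\kappa_n(\sigma)\beta(\sigma)$. We have $|\partial_yv|\le2/t$. By Lemma 8(1) and (5),
$$|\partial_y(DX)^n|\lesssim n\gamma(\sigma)^{n-1}\beta(\sigma)/s\lesssim\gamma(\sigma)^n\lambda/s .$$
We integrate by parts in $y$ in two ways, using (11), (13) and Lemma 8(5).

*First,* write $F(s,y)=-\partial_y\phi(s,y)$ with $|\phi(s)|_s\le\delta$. Moving the derivative to the other factors gives
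$$|I|_t\lesssim\delta\, e_n(\sigma)\,(t^{-1}+\lambda).$$

*Second,* write $\partial^{n+1}F(\sigma,X)=(\partial_yX)^{-1}\partial_y[\partial^nF(\sigma,X)]$. Move this derivative to the other factors, and use $|F(s)|_s\lesssim\delta/s$ and $|\partial F(s)|_s\lesssim\delta/s^2$. This gives
$$|I|_t\lesssim\delta\, e_n(\sigma)\,s^{-2}(1+\lambda^{-1}).$$

Use the first estimate for $s\le1/\lambda$ and the second for $s\ge\max(1,1/\lambda)$. For each $\sigma$, we obtain $\int|I|_t\,ds\lesssim\delta e_n(\sigma)$. By (16) and (14), the remaining contribution is
$$\lesssim\delta\int_1^te_n(\sigma)\frac{\sigma(t-\sigma)}t\,d\sigma\lesssim\delta^2M_n .$$
This proves (12).

### 6.6 Modified scattering

Return to the original time variable. We have $\|\partial^jE\|_\infty\lesssim\varepsilon\langle t\rangle^{-2-j}$ for $j\le1$, so $|\zeta|+|\partial_v\zeta|\lesssim\varepsilon\log\langle t\rangle$. Along a trajectory, put $Z=X-tV$ and $z=Z+\zeta(t,V)$. Then
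$$z'=-t\big(E(t,X)-E(t,tV)\big)+\partial_v\zeta\,E(t,X)=O\big(\varepsilon\langle t\rangle^{-2}(|z|+\log\langle t\rangle)\big),\qquad V'=O(\varepsilon\langle t\rangle^{-2}).$$

Take two trajectories that have the same coordinates $(z,v)$, in a bounded set, at the respective times $t_1<t_2$. Let $y=|\Delta Z|+\langle\tau\rangle^{1/2}|\Delta V|$. The preceding bounds give $y(t_1)\lesssim\langle t_1\rangle^{-1/2}$. The bound on $\partial E$ gives $-y'\lesssim\langle\tau\rangle^{-3/2}y$. Hence $y(0)\lesssim\langle t_1\rangle^{-1/2}$.

The measure-preserving maps $\Phi_{0,t}(z+tv-\zeta(t,v),v)$ therefore converge locally uniformly. Approximating $h_0$ in $L^1$ by continuous functions shows that the composition of $\mu+h_0$ with these maps converges in $L^1_{loc}$. This completes the proof of Theorem 4. ∎
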